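\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{\bf Gaussian Fluctuations of the Endemic SIS Epidemic on Random Regular Graphs: Berry--Esseen, Cram\'er and Wasserstein-$p$ Bounds in the Whole Supercritical Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the SIS epidemic, or contact process, on a random $d$-regular graph with $n$ vertices. Above the epidemic threshold the infection settles into a metastable state, and the infected fraction is known to converge to the survival probability on the $d$-regular tree. This law of large numbers leaves the size and shape of the fluctuations open. We prove that they are Gaussian of order $\sqrt n$ for every $d\ge3$ and every supercritical infection rate. The mean and variance are given by the tree up to an error that is bounded in probability. We obtain Berry--Esseen and local limit bounds of the optimal order $n^{-1/2}$, a Wasserstein-$p$ bound of order $p/\sqrt n$ for all $p\ge1$, and Cram\'er's tail estimate up to deviations linear in $n$. The results hold conditionally on the graph, for the quasi-stationary distribution and at all times from $1$ to $e^{c_0n}$.

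The bounds follow from a zero-free region for the generating function of the healthy set. Duality writes this function as the partition function of a gas of extinct outbreaks. The main step bounds the weight of the outbreaks through each single vertex, with no assumption that the infection rate is large.
\end{abstract}

\section{Introduction}

Many infections, and many computer viruses, leave no lasting immunity. Their standard network model is the SIS epidemic: infected vertices recover at rate $1$ and infect each neighbor at rate $\lambda$. On a finite network the infection eventually disappears, but above a threshold it first spends an exponentially long time in an endemic state. Planning for this state requires tail probabilities for the number $X$ of infected vertices, and not only its typical value.

On the complete graph $X$ is a birth--death chain, and its endemic law is approximately Gaussian \cite{ACD,Neal}. The basic sparse model is the random $d$-regular graph. Its threshold is the critical value $\lambda_1$ for survival on the $d$-regular tree \cite{MV,LS}. Lalley and Su \cite{LS} list the nature of the quasi-stationary state among the natural problems for this model, and they prove that $X/n$ concentrates at the tree survival probability. Finer statements are harder, because $X$ is not Markov, its moment equations do not close, and the dynamics is not reversible. To our knowledge, neither the order of the variance nor a central limit theorem was known in the endemic state. We therefore ask: \emph{is the endemic prevalence Gaussian throughout the supercritical phase, and how far into the tails?}

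\paragraph{Main Contributions} We answer this for all $d\ge3$ and $\lambda>\lambda_1$. Write $\tilde X=(X-n\rho)/(\sigma\sqrt n)$, where $\rho$ and $\sigma$ are constants defined on the tree.
\begin{itemize}
\item At constant deviations, $\tilde X$ satisfies central and local limit theorems with error $O(n^{-1/2})$.
\item At larger deviations $0\le x\le c\sqrt n$, we show that
\[
\P(\tilde X\ge x)=\Phi^c(x)\exp\Big(O\Big(\frac{1+x^3}{\sqrt n}\Big)\Big),
\]
where $\Phi^c$ is the standard normal tail. The lower tail obeys the same estimate.
\item The Wasserstein-$p$ distance from $\tilde X$ to the standard normal law is $O(p/\sqrt n)$, uniformly in $p\ge1$.
\item The multivariate generating function of the healthy set has no zeros in a polydisc whose radius does not depend on $n$. This gives Gaussian tail estimates for the number of infections in every large subpopulation.
\end{itemize}

\paragraph{Organization of the Paper} Section \ref{sec:model} defines the model, and Section \ref{sec:summary} compares the results with those for independent sums. Section \ref{sec:main} states the theorems. Sections \ref{sec:approach} and \ref{sec:sketch} explain the method and outline the proof. Sections \ref{sec:lit} and \ref{sec:future} cover related work and open questions. The Appendix contains the full proofs.

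\section{Model and Assumptions}\label{sec:model}

\subsection{Modeling and Notation}

Let $G$ be a uniform simple $d$-regular graph on a set $V$ of $n$ vertices, with $dn$ even. Each vertex carries a recovery clock of rate $1$, and a transmission clock of rate $\lambda$ on each of its $d$ half-edges. All clocks are independent Poisson processes. When a transmission clock of an infected vertex rings, the vertex across that edge becomes infected. We write $\P$ and $\E$ for the law of the clocks on a fixed graph.

Let $\xi^A_t$ be the infected set at time $t$ when $\xi_0^A=A$. All these processes use the same clocks, so $\xi_t^A=\bigcup_{v\in A}\xi_t^{\{v\}}$. The \emph{range} is $R(A)=\bigcup_t\xi_t^A$. For a single vertex $v$, write $R_v$ for the range and $\tau_v$ for the extinction time. For $1\le t\le\infty$ put
\[
D_v^t=\{\tau_v\le t\}\cap\{\tau_v<\infty\}.
\]
Self-duality \cite{Lig} says that $\P(\xi_t^V\cap A=\emptyset)=\P(\xi_t^A=\emptyset)$ for every $A$. Hence, for finite $t$,
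\begin{equation}\label{eq:dual}
V\setminus\xi_t^V\ \overset{d}{=}\ \{v:\tau_v\le t\}.
\end{equation}

For finite $t$, let $\pi_t$ be the law of $\xi_t^V$. Let $\pi_\infty$ be the quasi-stationary distribution. On a connected graph this is the unique law on nonempty sets that is preserved by the dynamics conditioned on survival. Started from it, the extinction time is exponentially distributed.

On the $d$-regular tree $\T$ with root $o$, define
\begin{equation}\label{eq:tree}
\rho_t=1-\P(D_o^t),\qquad \sigma_t^2=\sum_{v\in\T}\Cov\big(\one_{D_o^t},\one_{D_v^t}\big).
\end{equation}
Thus $\rho_\infty$ is the survival probability. By duality, $\sigma_\infty^2$ is the sum of the covariances between $o$ and all vertices under the upper invariant measure.

\paragraph{Notation} $Z$ is standard normal, with density $\phi$ and distribution function $\Phi=1-\Phi^c$. The Wasserstein distance $\mathcal W_p$ is the infimum of the $L^p$ distance over couplings. Positive constants $c,C$ depend only on $d$ and $\lambda$ unless stated otherwise, and may change from line to line. We always take $n$ large. The \emph{surplus} of a connected multigraph is its number of edges, minus its number of vertices, plus one.

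\subsection{Assumptions}

\begin{assumption}[Supercritical phase]\label{ass}
The parameters $d\ge3$ and $\lambda>\lambda_1$ are fixed, where $\lambda_1$ is the critical value for global survival on $\T$.
\end{assumption}

This includes the weak survival phase, in which the infection on $\T$ survives but leaves every finite set. We consider the times $\mathcal T_n=[1,e^{c_0n}]\cup\{\infty\}$, with $c_0>0$ fixed in Appendix \ref{app:growth}. Besides the basic properties of the contact process in \cite{Lig}, we use three published facts.

\begin{itemize}
\item[(F1)] A \emph{branch} is the component of $o$ after $d-1$ of the edges at $o$ are deleted from $\T$. Under Assumption \ref{ass}, the process on a branch started from $o$ has expected size at least $ce^{ct}$ at time $t$ \cite[Proposition 2.2]{LS}; see also \cite{MSZ}.
\item[(F2)] The configuration model pairs all half-edges uniformly at random. It is simple with probability bounded away from zero, and then has the law of $G$ \cite{Wor}. With probability tending to one, every set $B$ with $|B|\le n/2$ has at least $c|B|$ boundary edges in $G$ \cite{Bol}.
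\item[(F3)] Let $Y$ have mean $0$, variance $1$ and cumulants $|\kappa_j|\le(j-2)!/\Delta^{j-2}$ for $j\ge3$. Then for $0\le x\le c\Delta$,
\[
\P(Y\ge x)=\Phi^c(x)\,e^{O(x^3/\Delta)}\big(1+O((1+x)/\Delta)\big),
\]
with absolute constants \cite[Theorem 2.1]{DJS}.
\end{itemize}

\section{Summary and Analogy of Results}\label{sec:summary}

At each scale in Table \ref{tab}, the endemic prevalence satisfies the estimate that Cram\'er's theorem gives for a sum of $n$ independent bounded variables. In particular, the ratio to the Gaussian tail tends to one for $x=o(n^{1/6})$. The earlier law of large numbers corresponds to the last row, where it shows that the probability tends to zero.

\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
Regime & Deviation & Consequence of Theorem \ref{thm:main}\\
\midrule
Constant & $x=O(1)$ & $\P(\tilde X\ge x)=\Phi^c(x)+O(n^{-1/2})$\\
Near-constant & $x=o(n^{1/6})$ & $\P(\tilde X\ge x)/\Phi^c(x)\to1$\\
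Moderate & $1\ll x\ll\sqrt n$ & $\log\P(\tilde X\ge x)\sim-x^2/2$\\
Large & $x=y\sqrt n$, $0<y\le c$ & $\log\P(\tilde X\ge x)=-n\big(y^2/2+O(y^3)\big)+O(\log n)$\\
\bottomrule
\end{tabular}
\caption{Tail behavior of the standardized number of infected vertices.}\label{tab}
\end{table}

\section{Main Result}\label{sec:main}

\subsection{Tail Bounds for the Number of Infected Vertices}

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, the series in \eqref{eq:tree} converges, and $\sigma_t^2$ is bounded away from $0$ and $\infty$ uniformly in $1\le t\le\infty$.

Fix $\eta>0$. There are $c,C>0$, depending on $d,\lambda,\eta$, such that for all large $n$ the graph $G$ has the following properties with probability at least $1-\eta$. For every $t\in\mathcal T_n$, let $X=|\xi|$ with $\xi\sim\pi_t$, and let $\tilde X=(X-n\rho_t)/(\sigma_t\sqrt n)$.
\begin{enumerate}
\item[(a)] For all real $x$ and all integers $k$,
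\[
|\P(\tilde X\le x)-\Phi(x)|\le\frac C{\sqrt n},\qquad
\Big|\sigma_t\sqrt n\,\P(X=k)-\phi\Big(\frac{k-n\rho_t}{\sigma_t\sqrt n}\Big)\Big|\le\frac C{\sqrt n}.
\]
\item[(b)] For $0\le x\le c\sqrt n$ and either sign,
\[
\Big|\log\frac{\P(\pm\tilde X\ge x)}{\Phi^c(x)}\Big|\le C\,\frac{1+x^3}{\sqrt n}.
\]
\item[(c)] There is a coupling with $|\tilde X-Z|\le C(1+Z^2)/\sqrt n$ almost surely. Hence $\mathcal W_p(\tilde X,Z)\le Cp/\sqrt n$ for all $p\ge1$.
\end{enumerate}
\end{theorem}

The order $n^{-1/2}$ in the Kolmogorov and Wasserstein distances cannot be improved, because $\tilde X$ lives on a lattice with spacing of that order. The parameter $\eta$ enters only through the use of the tree constants for centering and scaling, as in the next proposition.

\begin{proposition}[Mean and variance]\label{prop:mom}
For every $\eta>0$ and all large $n$, with probability at least $1-\eta$ the graph $G$ satisfies
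\[
\sup_{t\in\mathcal T_n}\Big(|\E X-n\rho_t|+|\Var X-n\sigma_t^2|\Big)\le C/\eta .
\]
\end{proposition}

\subsection{Zero-Free Region and Subpopulations}

For $s\in\mathbb C^V$, define the generating function of the healthy set by
\[
\mathcal Z_t(s)=\E_{\xi\sim\pi_t}\prod_{v\notin\xi}(1+s_v).
\]

\begin{theorem}\label{thm:zero}
Under Assumption \ref{ass} there is $s_0>0$ such that the following holds with probability tending to one. For all $t\in\mathcal T_n$, the function $\mathcal Z_t$ has no zeros in the polydisc $\max_v|s_v|\le s_0$. Its analytic logarithm, normalized to vanish at $0$, satisfies
\[
|\log\mathcal Z_t(s)|\le2\,|\{v:s_v\ne0\}|.
\]
\end{theorem}

\begin{corollary}\label{cor}
With probability tending to one, the following holds for all $t\in\mathcal T_n$ and all $S\subset V$ with $|S|\ge C$. The variance of $|\xi\cap S|$ under $\pi_t$ lies in $[c|S|,C|S|]$. If $Y$ denotes $|\xi\cap S|$ standardized by its own mean and variance, then
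\[
\Big|\log\frac{\P(\pm Y\ge x)}{\Phi^c(x)}\Big|\le C\,\frac{1+x^3}{\sqrt{|S|}},\qquad0\le x\le c\sqrt{|S|}.
\]
\end{corollary}

\section{Our Approach}\label{sec:approach}

\subsection{Local Dependence and Its Limits}

By \eqref{eq:dual}, a vertex is healthy when its own outbreak has died. Such outbreaks are small, which suggests treating $X$ as a sum of locally dependent terms. However, the probability that an outbreak dies after reaching distance $k$ decays at a rate that is very small near $\lambda_1$. The number of vertices within distance $k$ grows like $(d-1)^k$. A bound based on distances therefore does not give summable correlations in the whole phase. We work with the set of vertices that an outbreak actually visits.

\subsection{A Gas of Extinct Outbreaks}

Appendix \ref{app:growth} fixes thresholds $L$ and $K=\lfloor L/2\rfloor$, both of order $n$. For given $t$, put
\[
h_v=\one_{D_v^t}\,\one\{|R_v|\le K\}.
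\]
The set $\{v:h_v=1\}$ is exponentially close in total variation to the healthy set under $\pi_t$. Call a nonempty set $A$ \emph{linked} if it is connected under the relation $R_u\cap R_v\ne\emptyset$. For a connected set $W\subset V$, define
\[
\zeta_s(W)=\sum_{\emptyset\ne A\subset W}\Big(\prod_{v\in A}s_v\Big)\,
\P\big(A\text{ is linked},\ R(A)=W,\ h_v=1\text{ for all }v\in A\big).
\]

\begin{lemma}\label{lem:gas}
We have
\[
\E\prod_v(1+s_vh_v)=\sum_{\{W_1,\dots,W_\ell\}}\ \prod_{i=1}^\ell\zeta_s(W_i),
\]
where the sum runs over all families of disjoint connected sets, including the empty family.
\end{lemma}

\begin{proof}
Expand the product as a sum over sets $A$, and split each $A$ into its maximal linked subsets. Their ranges are connected and disjoint. Conversely, linked sets with disjoint ranges are the maximal linked subsets of their union. The event in $\zeta_s(W)$ depends only on the clocks of vertices in $W$. These events are therefore independent for disjoint $W$.
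\end{proof}

To dominate the weights, let $R'$ be the range for an independent copy of the clocks. With a small constant $s_*$ fixed in Appendix \ref{app:weights}, set
\begin{equation}\label{eq:Lambda}
\Lambda(W)=\sum_{\substack{A,A'\subset W\\A\cup A'\neq\emptyset}}s_*^{|A|+|A'|}\,\P\big(R(A)\cup R'(A')=W\big).
\end{equation}
The second copy is needed only for the variance. Sums of weights always run over connected sets. The following estimate is the core of the proof.

\begin{proposition}[Uniform weight bound]\label{prop:weights}
There is $\gamma>0$ such that, with probability tending to one,
\[
\sum_{W\ni x,\ |W|=k}\Lambda(W)\le Ce^{-\gamma k/4}\qquad\text{for all }x\in V\text{ and }k\le L .
\]
The same bound holds on $\T$ for all $k$.
\end{proposition}

\section{Proof Sketch}\label{sec:sketch}

\paragraph{1. Drift} A set whose neighborhood has few cycles has many disjoint branches attached to it. By (F1) these branches make the infection grow. An exponential supermartingale then shows that dying after visiting $k$ vertices has probability at most $e^{-\gamma k}$.

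\paragraph{2. Counting seeds} We must also sum over the initial sets in \eqref{eq:Lambda}. We reveal the graph along with the epidemic. Joining $a$ seeds requires $a-1$ pairings that hit already known vertices, and this offsets the choice of the seeds. The supermartingale bound remains valid given all the randomness used for the pairings, so the two costs multiply. The result is Proposition \ref{prop:weights} on average over $x$.

\paragraph{3. From the average to every vertex} For $k$ larger than a multiple of $\log n$, Markov's inequality suffices. For smaller $k$, connected sets have bounded surplus. We bound the total weight of all shapes with a given surplus by applying Step 2 to an auxiliary graph whose size tends to infinity. A random renumbering of half-edges transfers this bound to each vertex of $G$.

\paragraph{4. From zeros to tails} Every weight $\zeta_s(W)$ contains a factor $s_v$. For small $s$ the gas is therefore dilute, however close $\lambda$ is to $\lambda_1$. This proves Theorem \ref{thm:zero}. Cauchy's estimate bounds all cumulants, and (F3) gives the tails.

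\section{Literature Review}\label{sec:lit}

\paragraph{Contact Process on Random Graphs}
The closest results are those of Lalley and Su \cite{LS}, who prove the law of large numbers, and of Mourrat and Valesin \cite{MV}, who prove exponentially long survival for $\lambda>\lambda_1$. Su \cite{Su} also studies this metastability. Our drift step adapts the disjoint-branch argument of \cite{MV}. Growing the graph together with the epidemic is a device used in \cite{LS}. Jahnel, L\"uchtrath and M\"onch \cite{JLM} relate metastable densities to local limits for general sparse graphs. These works concern the density and the extinction time, rather than the fluctuations of the prevalence.

\paragraph{Gaussian Limits for Epidemics}
Gaussian endemic limits are known under homogeneous mixing \cite{ACD,Neal}. For SIS epidemics on networks, Farka\v s et al.\ \cite{Far} develop a diffusion approximation for the variance. Theorem \ref{thm:main} concerns the exact process. For SIR epidemics, in which each vertex is infected at most once, Ball \cite{Ball} proves central limit theorems on configuration models. Central limit theorems for local statistics \cite{BR}, and for particle systems on geometric graphs at a fixed time \cite{BYY}, are also available. Our difficulty is uniformity as the time tends to infinity.

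\paragraph{Zeros and Cumulants}
Polymer gases and their convergence criteria go back to Gruber and Kunz \cite{GK} and Koteck\'y and Preiss \cite{KP}. The induction in Appendix \ref{app:zero} is the standard one from that theory. The passage from zero-free regions to Gaussian limits is surveyed in \cite{DJS}, and quantile couplings in \cite{MZ}. For percolation on nonamenable transitive graphs, Hermon and Hutchcroft \cite{HH} prove exponential tails for finite clusters and deduce analyticity. The random regular graph is not transitive, and Steps 2 and 3 above supply the substitute we need.

\section{Future Directions}\label{sec:future}

\begin{enumerate}
\item Our proof does not cover irregular degrees. There the graph itself should contribute fluctuations of order $\sqrt n$, and rare regions of low degree may destroy the uniform bound in Proposition \ref{prop:weights}.
\item Our constants are not explicit, and we do not track them as $\lambda\downarrow\lambda_1$. It remains to find how close to $\lambda_1$ the Gaussian limit persists when $\lambda$ depends on $n$.
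\item Theorem \ref{thm:main}(b) reaches only a small linear distance from the mean. The large deviation rate function on the rest of $[0,1]$ is not determined here.
\end{enumerate}

\appendix

\section{Growth and Persistence}\label{app:growth}

We allow loops and multiple edges. Probabilities concerning the graph are estimated in the configuration model. By (F2), passing to $G$ multiplies them by at most a constant.

Let $N$ be the number of infected vertices at time $T$ on a branch truncated at depth $r$, started from its root. By (F1) and monotone convergence, we can fix $T>0$ and $r\ge1$ with $\E N>4d$. Let $N'$ be the number of births up to time $T$ in a Yule process of rate $d\lambda$ started from one individual. It has a geometric tail. Choose $\beta>0$, and then $\gamma>0$, so small that
\begin{equation}\label{eq:const}
\E e^{-2\beta N}\le e^{-8d\beta},\qquad e^\gamma\big(\E e^{2\gamma N'}\big)^{1/2}\le e^\beta .
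\end{equation}
Put $q=d^{r+1}$ and $\delta=1/(4q)$.

\subsection{An Exponential Supermartingale}

Let $\mathcal N(B)$ be the subgraph formed by the edges with an endpoint within distance $r-1$ of $B$. It has at most $q|B|$ vertices and at most $q|B|$ edges. Call $B$ \emph{sparse} if $\mathcal N(B)$ has at most $|B|/4$ more edges than vertices. This holds whenever $\mathcal N(B)$ has at most $1+\delta$ edges per vertex.

Write $B_i=\xi^A_{iT}$, and let $I_i$ be the number of new infections during $(iT,(i+1)T]$.

\begin{lemma}\label{lem:drift}
If $B_i$ is sparse, then, given the past up to time $iT$,
\begin{equation}\label{eq:step}
\E\big[e^{-\beta|B_{i+1}|+\gamma I_i}\big]\le e^{-(\beta+\gamma)|B_i|}.
\end{equation}
Consequently, on a finite graph,
\begin{align}
\P\big(B_i\text{ is sparse for all }i,\ |R(A)|\ge k\big)&\le e^{-\gamma k},\label{eq:range}\\
\P\big(B_0,\dots,B_{i-1}\text{ are sparse},\ 0<|B_i|\le\ell\big)&\le e^{\beta\ell-\gamma i}.\label{eq:time}
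\end{align}
\end{lemma}

\begin{proof}
Let $B=B_i$, and take a breadth-first spanning forest of $\mathcal N(B)$ with root set $B$. At most $5|B|/4$ edges of $\mathcal N(B)$ lie outside the forest. They have at most $5|B|/2$ half-edges. Charge each of these to itself if it sits at a root. Otherwise charge it to the root half-edge through which the forest reaches its vertex.

At least $(d-5/2)|B|\ge|B|/2$ root half-edges receive no charge. Each of them starts a complete branch of depth $r$ in the forest. So at least $|B|/(2d)$ vertices of $B$ are roots of vertex-disjoint branches.

Restricting the infection to these branches bounds $|B_{i+1}|$ from below by a sum of at least $|B|/(2d)$ independent copies of $N$. Also, $I_i$ is stochastically dominated by a sum of $|B|$ independent copies of $N'$. Thus
\[
\E\big[e^{-\beta|B_{i+1}|+\gamma I_i}\big]
\overset{(a)}\le\big(\E e^{-2\beta N}\big)^{|B|/(4d)}\big(\E e^{2\gamma N'}\big)^{|B|/2}
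\overset{(b)}\le e^{-(\beta+\gamma)|B|},
\]
where $(a)$ is Cauchy--Schwarz and $(b)$ is \eqref{eq:const}.

It follows that
\[
M_i=\exp\Big(-\beta|B_i|+\gamma\sum_{l<i}(|B_l|+I_l)\Big),
\]
stopped at the first non-sparse $B_i$, is a supermartingale with $M_0\le1$. The infection dies almost surely, and $|R(A)|\le|A|+\sum_lI_l$. So $M_\infty\ge e^{\gamma k}$ on the event in \eqref{eq:range}. On the event in \eqref{eq:time}, $M_i\ge e^{\gamma i-\beta\ell}$. Markov's inequality gives both bounds.
\end{proof}

The proof applies unchanged to two processes with independent clocks on the same graph. One adds their sizes and infection counts, and requires both infected sets to be sparse. Then \eqref{eq:range} holds with $|R(A)|+|R'(A')|$ in place of $|R(A)|$.

\subsection{The Typical Graph}

\begin{lemma}\label{lem:graph}
There are constants $\varepsilon\in(0,1/4]$ and $J$ such that, with probability tending to one:
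\begin{enumerate}
\item[(G1)] every set of $v\le\varepsilon n$ vertices spans at most $(1+\delta)v$ edges;
\item[(G2)] every connected set of at most $(8/\gamma)\log n$ vertices has surplus at most $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pair the half-edges of a fixed set of $v\le n/4$ vertices one at a time. Each pairing stays in the set with conditional probability at most $2v/n$. So the expected number of sets of size $v$ spanning at least $v+\ell$ edges is at most
\[
\binom nv2^{dv}\Big(\frac{2v}n\Big)^{v+\ell}\le(2^{d+1}e)^v\Big(\frac{2v}n\Big)^\ell .
\]
For (G1), take $\ell=\lfloor\delta v\rfloor+1$. If $\varepsilon$ is small, each term with $v\le\varepsilon n$ is at most $2^{-v}$, and it tends to zero for fixed $v$. For (G2), take $\ell=J$ large and sum over $v\le(8/\gamma)\log n$.
\end{proof}

Set
\[
L=\lfloor\varepsilon n/q\rfloor,\qquad K=\lfloor L/2\rfloor,\qquad c_0=\gamma\varepsilon/(4q).
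\]
Call $G$ \emph{good} if it satisfies (G1), (G2) and the expansion property in (F2). In a good graph, every set of at most $L$ vertices is sparse. Applying \eqref{eq:step} to a subset of size $L$ and using monotonicity gives
\begin{equation}\label{eq:persist}
\P\big(|B_{i+1}|<L\mid B_i\big)\le e^{-\gamma L}\qquad\text{whenever }|B_i|\ge L .
\end{equation}

\subsection{Comparison with the Truncated Outbreaks}

\begin{lemma}\label{lem:trunc}
There is $c_1>0$ such that the following hold for good $G$, all $t\in\mathcal T_n$ and $\xi\sim\pi_t$.
\begin{enumerate}
\item[(a)] The laws of $V\setminus\xi$ and $\{v:h_v=1\}$ are within total variation distance $e^{-c_1n}$.
\item[(b)] $\Var|\xi\cap S|\ge c|S|$ for every $S\subset V$.
\item[(c)] For each $u_0>0$ there is $c'>0$ such that $|\E e^{\mathrm iu|\xi|}|\le e^{-c'n}$ for $u_0\le|u|\le\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Finite $t$.} If the outbreak from $v$ dies by time $t$, then either all $|B_i|\le L$, or the size drops below $L$ after exceeding it. By \eqref{eq:range} and \eqref{eq:persist},
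\begin{equation}\label{eq:die}
\P(\tau_v\le t,\ |R_v|\ge k)\le e^{-\gamma k}+(t/T+1)e^{-\gamma L}.
\end{equation}
Take $k=K$, sum over $v$, and use \eqref{eq:dual}. This proves (a).

With $k=1$, \eqref{eq:die} gives $\P(\tau_v>t)\ge c$. Also $\P(\tau_v\le t)\ge(1-e^{-1})e^{-d\lambda}$, since $t\ge1$. The states of different vertices are positively correlated under $\pi_t$ by Harris's inequality \cite{Lig}. This proves (b).

For (c), let $t'$ be the last multiple of $T$ in $[0,t-1]$. By \eqref{eq:persist}, $|\xi^V_{t'}|\ge L$ except with probability $e^{-cn}$. Select at least $L/(d+1)$ pairwise non-adjacent vertices of $\xi^V_{t'}$. Except with probability $e^{-cn}$, at least $cn$ of them see no transmission clock ring on any incident edge during $(t',t]$. Condition on all clocks except the recovery clocks of these vertices in $(t',t]$. Then $|\xi_t^V|$ is a constant plus a binomial variable with at least $cn$ trials. Its success probability lies in $[e^{-T-1},e^{-1}]$, which gives (c).

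\emph{The case $t=\infty$.} Let $i=\lceil(\beta+\gamma)L/\gamma\rceil$ and $t_0=2iT+1=O(n)$. By \eqref{eq:time} and \eqref{eq:persist}, from any initial set,
\begin{equation}\label{eq:dich}
\P(0<|B_i|<L)\le(i+1)e^{-\gamma L}.
\end{equation}
Fix $A$ and $v$. Let $B=\xi^A_{iT}$, and let $B'$ be the set of vertices whose infection at time $iT+1$ would make $v$ infected at time $t_0$. By time reversal, $B'$ has the law of $\xi^{\{v\}}_{iT}$. The sets $B$, $B'$ and the clocks in $(iT,iT+1]$ are independent.

Suppose $|B|,|B'|\ge L$. By expansion, any two sets of size at least $L/2$ are within a bounded distance $\ell$ of each other. Repeatedly choose a path of length at most $\ell$ from $B$ to $B'$, and delete from $B$ all vertices within distance $\ell$ of that path. This produces $cn$ vertex-disjoint paths. Each transmits the infection during the middle unit interval with probability at least $c$, independently of the others. Together with \eqref{eq:dich}, this shows
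\[
\P\big(\xi^A_{t_0}\ne\emptyset,\ v\in\xi^V_{t_0}\setminus\xi^A_{t_0}\big)\le e^{-cn}.
\]

Started from $\pi_\infty$, the extinction time is exponential. By \eqref{eq:die} it exceeds $e^{c_0n}$ with probability at least $c$, so its rate is at most $Ce^{-c_0n}$. Draw $A$ from $\pi_\infty$ and sum the last display over $v$. Quasi-stationarity then gives
\[
d_{TV}(\pi_\infty,\pi_{t_0})\le e^{-cn}.
\]
Thus (b) and (c) pass from $t_0$ to $\infty$. So does (a), because \eqref{eq:time} gives $\P(|R_v|\le K,\ \tau_v>t_0)\le e^{-\gamma L}$.
\end{proof}

\section{Proof for Proposition \ref{prop:weights}: Uniform Weight Bound}\label{app:weights}

Choose $s_*\in(0,1/3]$ with $2q\sqrt{6s_*}\le\gamma/2$. Let $\mathbf E_m$ denote expectation over the configuration model on $m$ vertices.

\subsection{First Moment}

\begin{lemma}\label{lem:first}
Let $k\ge1$, $j\ge0$ and $M=qk\le m/2$. Then
\[
\mathbf E_m\sum_W\Lambda(W)\le m\Big(\frac{2M^2}m\Big)^je^{-\gamma k/2}.
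\]
The sum runs over connected sets $W$ of size $k$ and surplus at least $j$, all of whose subsets are sparse.
\end{lemma}

\begin{proof}
Fix $A,A'$ with $a=|A\cup A'|\ge1$. Let $\mathcal E$ be the event that $W=R(A)\cup R'(A')$ is one of the sets in the sum.

\emph{Exploration.} We generate the graph from independent uniform variables $U_1,U_2,\dots$ on $[0,1]$, independent of the clocks. Whenever a vertex $v$ is first infected in either process, including at time zero, we reveal the edges of $\mathcal N(\{v\})$ in a fixed breadth-first order. A vertex is \emph{known} if it lies in $A\cup A'$ or on a revealed edge.

For the $l$-th pairing, list the available partner half-edges, with those at known vertices first, and use $U_l$ to select one uniformly. Call the pairing a \emph{collision} if the partner is at a known vertex. After both processes die, complete the pairing uniformly. For every fixed realization of the clocks, this procedure samples the configuration model. The graph is therefore independent of the clocks.

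\emph{Cost of the collisions.} On $\mathcal E$, the graph revealed before completion is $\mathcal N(W)$. It is connected, has surplus at least $j$, and has at most $M$ vertices and $M$ edges. Each pairing that is not a collision adds one known vertex. So the surplus equals the number of collisions minus $(a-1)$, and there are at least $a-1+j$ collisions.

At each of these steps, at least $dm/2$ partners are available and at most $dM$ of them are at known vertices. A collision thus forces $U_l\le2M/m$. Hence $\mathcal E$ is contained in
\[
\mathcal C=\big\{U_l\le2M/m\text{ for at least }a-1+j\text{ indices }l\le M\big\}.
\]
This event depends only on $(U_l)$, and its probability is at most $(2M^2/m)^{a-1+j}/(a-1)!$.

\emph{Cost of extinction.} Condition on the whole sequence $(U_l)$. The clocks keep their law. At time $iT$, the graphs $\mathcal N(B_i)$ of both processes have already been revealed. So their sparsity, and the branches used in Lemma \ref{lem:drift}, are determined by the past. The Yule bound holds however the remaining edges are revealed. Thus \eqref{eq:step} and the two-process version of \eqref{eq:range} hold under this conditioning. On $\mathcal E$, all infected sets are sparse and $|R(A)|+|R'(A')|\ge k$. Therefore $\mathcal E$ has probability at most $e^{-\gamma k}$ times that of $\mathcal C$.

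\emph{Summation.} The pairs $(A,A')$ with a given union of size $a$ have total weight $(2s_*+s_*^2)^a\le(3s_*)^a$. The expectation in the lemma is therefore at most
\begin{align*}
e^{-\gamma k}\sum_{a\ge1}\frac{(3s_*m)^a}{a!}\,\frac{(2M^2/m)^{a-1+j}}{(a-1)!}
&=3s_*m\Big(\frac{2M^2}m\Big)^je^{-\gamma k}\sum_{a\ge1}\frac{(6s_*M^2)^{a-1}}{a!\,(a-1)!}\\
&\overset{(a)}\le m\Big(\frac{2M^2}m\Big)^je^{-\gamma k+2M\sqrt{6s_*}} .
\end{align*}
Inequality $(a)$ uses $\sum_{l\ge0}y^l/(l!)^2\le e^{2\sqrt y}$. The choice of $s_*$ completes the proof.
\end{proof}

\subsection{Large Sets}

Let $(8/\gamma)\log n\le k\le L$. Under (G1), all subsets of a set of size $k$ are sparse. Apply Lemma \ref{lem:first} with $m=n$ and $j=0$, and then Markov's inequality. The probability that (G1) holds and $\sum_{|W|=k}\Lambda(W)>e^{-\gamma k/4}$ is at most $ne^{-\gamma k/4}$. The sum of these probabilities over $k$ is $O(1/n)$. This proves the proposition for such $k$.

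\subsection{Small Sets}

A \emph{pattern} is a finite connected multigraph with $d$ numbered half-edges at each vertex, some of which may be unpaired. Isomorphisms must preserve the numbers. A connected set $W$ induces a pattern, in which the half-edges leaving $W$ are unpaired.

The weight $\Lambda(W)$ depends only on this pattern. Indeed, a range stays inside $W$ exactly when no unpaired half-edge rings while its vertex is infected. The weight is also unchanged by renumbering half-edges.

Call a pattern \emph{thin} if each of its subgraphs has at most $1+\delta$ edges per vertex. Let $\mathcal P_{k,j}$ be the finite set of isomorphism classes of rooted thin patterns with $k$ vertices and surplus $j$.

\emph{Total weight of patterns.} Fix $F\in\mathcal P_{k,j}$ and let $m\to\infty$. Consider the event that a given vertex is the root of an induced copy $W$ of $F$, with $\mathcal N(W)$ consisting of $F$ and attached trees. Its probability is
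\[
(1+o(1))\,d^{-(k-1)}(dm)^{-j}.
\]
To see this, note that each edge of a spanning tree must enter a new vertex through a prescribed number. Each of the other $j$ edges must hit one prescribed half-edge. The remaining boundedly many pairings reach new vertices with probability $1-o(1)$.

Attaching trees preserves thinness, since each added edge can be charged to its outer endpoint. So all subsets of such a copy are sparse. Each set $W$ has $k$ possible roots. Letting $m\to\infty$ in Lemma \ref{lem:first} therefore gives
\begin{equation}\label{eq:patterns}
d^{-(k-1)}\sum_{F\in\mathcal P_{k,j}}\Lambda(F)\le k\,(2dq^2k^2)^j\,e^{-\gamma k/2}.
\end{equation}

\emph{Transfer to a given vertex.} Let $G$ be good, $x\in V$ and $k<(8/\gamma)\log n$. By (G1) and (G2), every connected $W\ni x$ of size $k$, rooted at $x$, induces a pattern in $\bigcup_{j\le J}\mathcal P_{k,j}$. A rooted pattern occurs at $x$ in at most one way, because the numbers determine the embedding.

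Now renumber the half-edges at every vertex of $G$ independently and uniformly. This does not change $\sum_{W\ni x,|W|=k}\Lambda(W)$. A given $F$ then occurs at $x$ with probability at most $d^{-(k-1)}$. Indeed, along a spanning tree, each new vertex must be entered through a prescribed number, which has conditional probability $1/d$. Averaging over the numbering and using \eqref{eq:patterns},
\[
\sum_{W\ni x,\ |W|=k}\Lambda(W)\le\sum_{j=0}^Jk\,(2dq^2k^2)^je^{-\gamma k/2}\le Ce^{-\gamma k/4}.
\]
On $\T$ the same argument works for every $k$, with $j=0$. \qed

\section{Proof for Theorem \ref{thm:zero}: Zero-Free Region}\label{app:zero}

Let $G$ be good and satisfy Proposition \ref{prop:weights}. Decrease $c_1$ so that $ne^{-\gamma K}\le e^{-c_1n}$. Choose $\alpha\in(0,1/2]$ with
\[
(1-\alpha)^{-1}\le e^{\min\{\gamma/8,\,c_1/4\}}.
\]
We claim that for a small enough $s_0\le s_*$ with $1+s_0\le e^{c_1/4}$,
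\begin{equation}\label{eq:crit}
\sum_{W\ni x}|\zeta_s(W)|\,(1-\alpha)^{-|W|}\le\alpha\qquad\text{for all }x\in V\text{ and }\max_v|s_v|\le s_0 .
\end{equation}

For $|W|\le L$ we have $|\zeta_s(W)|\le(s_0/s_*)\Lambda(W)$. By Proposition \ref{prop:weights}, these sets contribute at most $Cs_0\le\alpha/2$.

For the larger sets, fix $A$ and order its elements. Suppose that $h_v=1$ on $A$ and $|R(A)|>L$. Since each $|R_v|\le K$, some initial segment of $A$ has a range of size in $(K,L]$. By \eqref{eq:range}, this has probability at most $ne^{-\gamma K}$. Summing over $A$, the sets with $|W|>L$ contribute at most
\[
(1-\alpha)^{-n}(1+s_0)^ne^{-c_1n}\le e^{-c_1n/2}\le\alpha/2 .
\]
This proves \eqref{eq:crit}.

For $U\subset V$, let $\Xi_U$ be the sum in Lemma \ref{lem:gas} restricted to families of subsets of $U$. For $x\in U$,
\[
\Xi_U=\Xi_{U\setminus\{x\}}+\sum_{W:\,x\in W\subset U}\zeta_s(W)\,\Xi_{U\setminus W}.
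\]
We show by induction on $|U|$ that $\Xi_U\ne0$ and $|\Xi_U/\Xi_{U\setminus\{x\}}-1|\le\alpha$. Removing the vertices of $W\setminus\{x\}$ one at a time, the induction hypothesis gives
\[
|\Xi_{U\setminus W}/\Xi_{U\setminus\{x\}}|\le(1-\alpha)^{-(|W|-1)}.
\]
Then \eqref{eq:crit} completes the step.

It follows that $|\Xi_V|\ge(1-\alpha)^n$, and that each ratio has an analytic logarithm of modulus at most $1$. If $s$ vanishes outside $S$, then $\Xi_{V\setminus S}=1$, and so $|\log\Xi_V|\le|S|$. Finally, Lemmas \ref{lem:gas} and \ref{lem:trunc}(a) give
\[
|\mathcal Z_t(s)/\Xi_V-1|\le2(1+s_0)^n(1-\alpha)^{-n}e^{-c_1n}\le2e^{-c_1n/2}.
\]
Hence $\mathcal Z_t(s)\ne0$, and $|\log\mathcal Z_t(s)|\le|S|+1\le2|S|$ for nonempty $S$. \qed

\section{Proof for Proposition \ref{prop:mom}: Mean and Variance}\label{app:mom}

\paragraph{Comparison with the tree}
Let $\Theta$ be a function of patterns that is invariant under renumbering and satisfies $0\le\Theta\le\Lambda$. Put
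\[
\Theta_\T=\sum_{W:\,o\in W\subset\T}\frac{\Theta(W)}{|W|}.
\]
This is at most $C$ by Proposition \ref{prop:weights}. For $x\in V$, identify $\T$ with the universal cover of the graph rooted at $x$, addressing its vertices by half-edge numbers. Call a finite subtree $W\ni o$ \emph{missing at $x$} unless $|W|\le K$ and it projects bijectively onto a set that induces a tree. The other subtrees correspond bijectively to the induced trees through $x$ with at most $K$ vertices. Hence
\begin{equation}\label{eq:defect}
\Big|\sum_{W\subset V,\,|W|\le K}\Theta(W)-n\Theta_\T\Big|\le\mathcal D,
\end{equation}
where
\[
\mathcal D=\sum_{\substack{W\subset V,\ |W|\le K\\\text{surplus}\ge1}}\Lambda(W)+\sum_{x\in V}\ \sum_{W\text{ missing at }x}\Lambda(W).
\]
The quantity $\mathcal D$ does not depend on $\Theta$.

By Lemma \ref{lem:first} with $j=1$, the first sum in $\mathcal D$ has expectation at most $C$ on the event (G1). A given subtree of size $k\le K$ can be missing only if one of at most $dk$ pairings hits a vertex already seen. This has probability at most $Ck^2/n$, and the same bound is trivial for $k>K$. By the tree case of Proposition \ref{prop:weights}, the second sum has expectation at most $\sum_kCk^2e^{-\gamma k/4}\le C$. So $\mathcal D\le C/\eta$ except with probability $\eta/2+o(1)$.

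\paragraph{The moments}
Let $H=\sum_vh_v$, and let primes refer to an independent copy of the clocks. Define
\begin{align*}
\Theta_1(W)&=\sum_{v\in W}\P(D_v^t,\ R_v=W),\\
\Theta_2(W)&=\sum_{u,v\in W}\P(D_u^t,\ D_v^t,\ R_u\cap R_v\ne\emptyset,\ R_u\cup R_v=W),\\
\Theta_3(W)&=\sum_{u,v\in W}\P(D_u^t,\ (D_v^t)',\ R_u\cap R'_v\ne\emptyset,\ R_u\cup R'_v=W).
\end{align*}
Each is at most $2s_*^{-2}\Lambda(W)$, for every $t$. Clearly $\E H=\sum_{|W|\le K}\Theta_1(W)$.

Outcomes with prescribed disjoint ranges are independent. They therefore cancel in $\E h_uh_v-\E h_uh'_v$, which leaves
\[
\Cov(h_u,h_v)=\E[h_uh_v;\,R_u\cap R_v\ne\emptyset]-\E[h_uh'_v;\,R_u\cap R'_v\ne\emptyset].
\]
By Proposition \ref{prop:weights}, unions of size in $(K,2K]$ contribute $O(ne^{-\gamma K/4})$ in total. Thus
\[
\Var H=\sum_{|W|\le K}(\Theta_2-\Theta_3)(W)+o(1).
\]

On $\T$, an outbreak that dies has finite range, so the same covariance identity holds for the indicators $\one_{D_v^t}$. The mass-transport principle on $\T$ \cite[Chapter 8]{LP} gives
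\[
(\Theta_1)_\T=1-\rho_t,\qquad(\Theta_2)_\T-(\Theta_3)_\T=\sigma_t^2 .
\]
In particular, the series in \eqref{eq:tree} converges absolutely and $\sigma_t^2\le C$. Its terms are nonnegative by Harris's inequality, so
\[
\sigma_t^2\ge\rho_t(1-\rho_t)\ge\rho_\infty(1-\rho_1)>0 .
\]

By Lemma \ref{lem:trunc}(a), the means and variances of $X$ and $n-H$ differ by $O(n^2e^{-c_1n})$. Applying \eqref{eq:defect} to $s_*^2\Theta_i/2$ for $i=1,2,3$ proves the proposition. \qed

\section{Proof for Corollary \ref{cor} and Theorem \ref{thm:main}: Tail Bounds}

\paragraph{Proof for Corollary \ref{cor}}
Take $s_v=e^{-z}-1$ on $S$ and $s_v=0$ elsewhere. Then
\[
\E e^{z|\xi\cap S|}=e^{z|S|}\mathcal Z_t(s).
\]
Theorem \ref{thm:zero} applies for $|z|\le z_0:=\log(1+s_0)$. Cauchy's estimate gives
\begin{equation}\label{eq:cum}
\big|\kappa_j(|\xi\cap S|)\big|\le2|S|\,j!\,z_0^{-j},\qquad j\ge2 .
\end{equation}
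Together with Lemma \ref{lem:trunc}(b), this proves the variance bounds. It also verifies the hypothesis of (F3) for $\pm Y$, with $\Delta=c\sqrt{|S|}$. After decreasing $c$ and taking $|S|\ge C$, the last factor in (F3) lies in $[1/2,3/2]$. Taking logarithms proves the corollary. \qed

\paragraph{Proof for Theorem \ref{thm:main}}
The claims about $\sigma_t$ were proved in Appendix \ref{app:mom}. Let $G$ be good and satisfy Corollary \ref{cor}, Theorem \ref{thm:zero} and Proposition \ref{prop:mom}, the last with $\eta/2$. Constants may now depend on $\eta$. Write $\mu=\E X$, $b^2=\Var X$ and $Y=(X-\mu)/b$.

\emph{Kolmogorov bound and part (b).} For $0\le x\le c\sqrt n$ with $c$ small, the corollary with $S=V$ gives
\[
|\P(\pm Y\ge x)-\Phi^c(x)|\le\Phi^c(x)\big(e^{C(1+x^3)/\sqrt n}-1\big)\le C/\sqrt n .
\]
For larger $x$, both tails are at most $e^{-cn}$ by monotonicity.

By Proposition \ref{prop:mom}, $\{\pm\tilde X\ge x\}=\{\pm Y\ge x'\}$ with $|x'-x|\le C/\sqrt n+Cx/n$. This shift changes $\Phi^c$ by $O(n^{-1/2})$, and changes $\log\Phi^c$ by $O((1+x^2)/\sqrt n)$. The first bound in (a) and part (b) follow. When $x'<0$, part (b) follows from the Kolmogorov bound.

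\emph{Local bound.} By \eqref{eq:cum}, there is $u_0>0$ such that for $|u|\le u_0$,
\[
\big|\E e^{\mathrm iu(X-\mu)}-e^{-b^2u^2/2}\big|\le Cn|u|^3e^{-b^2u^2/4}.
\]
The right side has integral $O(1/n)$. Lemma \ref{lem:trunc}(c) handles $u_0\le|u|\le\pi$. Fourier inversion gives
\[
\P(X=k)=b^{-1}\phi\big((k-\mu)/b\big)+O(1/n)
\]
uniformly in $k$. By Proposition \ref{prop:mom}, replacing $\mu$ and $b$ with $n\rho_t$ and $\sigma_t\sqrt n$ costs another $O(1/n)$.

\emph{Part (c).} Let $F$ be the distribution function of $\tilde X$. For $y\ge-1$, the derivative of $-\log\Phi^c$ at $y$ is at least $c(1+|y|)$. So part (b) implies
\[
\Phi\big(x-w(x)\big)\le F(x)\le\Phi\big(x+w(x)\big),\qquad w(x)=\frac{C(1+x^2)}{\sqrt n},\quad|x|\le c\sqrt n .
\]
Use the quantile coupling $\tilde X=F^{-1}(\Phi(Z))$. Suppose $|Z|\le c'\sqrt n$ with $c'$ small. Then $w(Z\pm2w(Z))<2w(Z)$, and hence
\[
F\big(Z-2w(Z)\big)<\Phi(Z)\le F\big(Z+2w(Z)\big).
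\]
This gives $|\tilde X-Z|\le2w(Z)$. If instead $|Z|>c'\sqrt n$, the deterministic bound $|\tilde X|\le C\sqrt n$ gives $|\tilde X-Z|\le CZ^2/\sqrt n$. Finally, $\|Z^2\|_{L^p}\le Cp$ yields the Wasserstein bound. \qed

\end{document}
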